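\documentclass{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\trn}[1]{|#1|_{\mathrm{tr}}}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Enlargeable metrics and the Bochner formula}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give an elementary proof of the theorem of Cecchini and Schick that the scalar curvature of an enlargeable metric is never uniformly positive. The dimension is arbitrary, and neither a spin structure nor completeness is assumed. The proof uses no minimal hypersurfaces, no index theory and no induction on the dimension. We deform a map to a torus by solving one elliptic system, and apply the Bochner formula for vector fields to a smoothed polar factor of its differential.
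\end{abstract}

\maketitle

\section{Introduction}

A manifold which is large in all directions should not have uniformly positive scalar curvature. Two classical techniques lead to statements of this kind. The Dirac operator, as used by Gromov and Lawson~\cite{GL80,GL83}, works in every dimension but needs a spin structure. The descent along minimal hypersurfaces of Schoen and Yau~\cite{SY79} needs no spin structure, but in high dimensions it has to pass through singular hypersurfaces. In this paper we treat the following notion of largeness without either technique.

\begin{definition}
A smooth map $f$ between Riemannian manifolds is \emph{$\epsilon$-contracting} if $|df(v)|\leq\epsilon|v|$ for all tangent vectors $v$. A Riemannian metric on a connected oriented $n$-manifold without boundary is \emph{enlargeable} if, for each $\epsilon>0$, some connected Riemannian covering admits an $\epsilon$-contracting map to the unit sphere $S^n$ which is constant outside a compact set and has nonzero degree. A manifold is \emph{enlargeable} if all its metrics are.
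\end{definition}

Gromov and Lawson proved the next theorem for complete metrics on spin manifolds. The general statement is the main result of~\cite{CS21}, and our aim is to give it a simpler proof.

\begin{theorem}[Cecchini--Schick]\label{T:main}
If $g$ is an enlargeable metric, not necessarily complete, then $\inf\scal(g)\leq0$. In particular, no closed enlargeable manifold has a metric of positive scalar curvature.
\end{theorem}

\begin{remark}
The earlier proofs known to us all descend along singular hypersurfaces. The one in~\cite{CS21} rests on the existence and regularity theory of minimal slicings~\cite{SY17}. Bi and Zhu~\cite{BZ26} use $\mu$-bubbles, the packing estimates of Naber and Valtorta, and a conformal blow-up of the singular set related to that of Brendle and Wang~\cite{BW26}. The shortest route we know is through Bi's proof~\cite{Bi26} of the sharp cube inequality, which adapts ideas from~\cite{OAI26}. It needs the regularity theory of perimeter minimizers, a stratification of the singular set, Hardy inequalities near that set, and the Michael--Simon inequality.
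\end{remark}

We deduce Theorem~\ref{T:main} from an inequality for maps to flat tori. For a point $y$ of a flat torus $\RR^n/\Lambda$, let $|y|$ be its distance from $0$. For a linear map $P$, let $\trn P$ be the sum of its singular values.

\begin{theorem}\label{T:inequality}
Let $(M,g)$ be a closed oriented Riemannian $n$-manifold and let $\phi\colon M\to\RR^n/\Lambda$ be a smooth map of nonzero degree. Then
\[
\min_M\big(\scal(g)+|\phi|^2-2\,\trn{d\phi}\big)\ \leq\ 0\,.
\]
\end{theorem}

Beyond basic facts on Sobolev spaces and the degree, the proof uses the Bochner formula, Schauder's fixed point theorem, the $L^p$ theory of the Laplacian, and difference quotients.

\begin{remark}\label{R:idea}
Here is the idea; nothing below depends on this remark. Let $w=\phi+u$ with $u\colon M\to\RR^n$. Where $dw$ is invertible, its orthogonal polar factor is an orthonormal frame $\sigma=(\sigma_1,\dots,\sigma_n)$. Put $H_i=\Div\sigma_i$. Every orthonormal frame satisfies
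\[
\scal+|H|^2+2\sum_i\sigma_i(H_i)=-\sum_i\tr(\nabla\sigma_i\circ\nabla\sigma_i)\,.
\]
The first observation is that, for a polar frame, the symmetry of $\nabla dw$ makes the right-hand side nonpositive. If we could solve $H=u$, Theorem~\ref{T:inequality} would follow by evaluating at a regular zero of $w$. That equation is very degenerate. The second observation is that the system~\eqref{E:system} below does the same job and has Lipschitz solutions of class $W^{2,2}$, which is enough to integrate by parts.
\end{remark}

\begin{remark}
The formula for scalar curvature in a frame is classical, and Nester~\cite{Ne89} combined it with a gauge condition on the frame in dimension three. Stern~\cite{St22} obtained three-dimensional obstructions from the Bochner formula for harmonic maps to the circle. Hirsch~\cite{Hi26} gave a Bochner formula which relates the slicing, spinor and level set identities. Without smoothing, the energy behind~\eqref{E:system} is the relaxed Kohn--Strang functional of optimal design~\cite{KS86,AF98}, although we use no result about it. Expressions like the one in Theorem~\ref{T:inequality}, and the tangent function in Section~\ref{S:doubling}, are familiar from $\mu$-bubbles and Callias operators~\cite{Gr23,CZ24}. The passage from spheres to torical bands is taken from~\cite{GL83,Gr18}, and the doubling of the band from~\cite{CS21}.
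\end{remark}

Section~\ref{S:inequality} contains the proof of Theorem~\ref{T:inequality}. In Section~\ref{S:doubling} we derive a width estimate for bands, and from it Theorem~\ref{T:main}.

\section{\bf A scalar curvature inequality for maps to tori}\label{S:inequality}

In Subsection~\ref{SS:polar} we smooth the polar decomposition and collect its pointwise properties. In Subsection~\ref{SS:system} we solve the elliptic system, and in Subsection~\ref{SS:proof} we prove Theorem~\ref{T:inequality}.

Passing to a component and choosing the orientation, we assume that $M$ is connected and $\deg\phi>0$. We identify one-forms with vector fields and take divergences of $\RR^n$-valued one-forms componentwise. Curvature enters only through the integrated Bochner formula
\begin{equation}\label{E:bochner}
\int_M\Div V\,\Div W=\int_M\tr(\nabla V\circ\nabla W)+\Ric(V,W)\,,
\end{equation}
which holds, by density, for all vector fields $V,W$ of class $W^{1,2}$.

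\subsection{A smoothed polar decomposition}\label{SS:polar}
Fix $\tau\in(0,1]$ and set
\[
\mu(\lambda)=\sqrt{\lambda^2+\tau^2/4}\,,\qquad s(\lambda)=\frac{\lambda}{\mu(\lambda)+\tau/2}\,,
\qquad\text{so that}\qquad 1-s^2=\frac{\tau}{\mu+\tau/2}\,.
\]
For a linear map $P\colon T_xM\to\RR^n$ with singular values $\lambda_1,\dots,\lambda_n$, write $\mu_i=\mu(\lambda_i)$ and $s_i=s(\lambda_i)\in[0,1)$, and define
\[
U=\sum_i\int_0^{\lambda_i}s(\lambda)\,d\lambda\,,\qquad
\sigma=P\Big(\frac\tau2+\sqrt{P^*P+\tau^2/4}\Big)^{-1},\qquad
G=1-\sigma^*\sigma\,.
\]
The function $U$ is the trace of an analytic function of $P^*P$. It is therefore smooth in $P$, and its gradient is $\sigma$. We regard the positive symmetric endomorphism $G$ also as a bilinear form. It measures the failure of $\sigma$ to be orthogonal.

Since $s$ is increasing and $s(\tau)\geq1/2$, we have $U\leq\sum s_i\lambda_i$ and $\lambda_i\leq2U+\tau$. Consequently
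\begin{equation}\label{E:basic}
PG=\tau\sigma\,,\qquad \mu_i+\frac\tau2\leq2(U+\tau)\,,\qquad
\frac{\tau}{2(U+\tau)}\leq1-s_i^2\leq\frac{\tau}{\lambda_i}\,.
\end{equation}
Choose orthonormal bases of $T_xM$ and $\RR^n$ in which $P=\operatorname{diag}(\lambda_i)$. Differentiating $PG=\tau\sigma$ in a direction $\dot P$ gives
$(1-s_i^2)(1-s_j^2)\dot P_{ij}=\tau(\dot\sigma_{ij}+s_is_j\dot\sigma_{ji})$.
As $\tau(1-s_i^2s_j^2)=(\mu_i+\mu_j)(1-s_i^2)(1-s_j^2)$, this is equivalent to
\begin{equation}\label{E:derivative}
\dot\sigma_{ij}=\frac{\dot P_{ij}-s_is_j\dot P_{ji}}{\mu_i+\mu_j}\,.
\end{equation}
So the Hessian of $U$ is diagonalized by the elementary symmetric and skew-symmetric matrices, with eigenvalues $(1\mp s_is_j)/(\mu_i+\mu_j)\in(0,2/\tau]$. In particular $U$ is convex, and both $U$ and $\sigma$ are globally Lipschitz functions of $P$.

Now let $P=(P_1,\dots,P_n)$ be a \emph{closed} $\RR^n$-valued one-form of class $W^{1,2}$. Then $U$ and $\sigma=(\sigma_1,\dots,\sigma_n)$ are of class $W^{1,2}$ on $M$. Put
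\[
J=\det P\,,\qquad H=\Div\sigma\,,\qquad D=\langle\nabla P,\nabla\sigma\rangle\,,\qquad
Q=\sum_i\tr(\nabla\sigma_i\circ\nabla\sigma_i)\,.
\]

\begin{lemma}\label{L:pointwise}
Let $\lambda=\min_i\lambda_i$. The following hold almost everywhere.
\begin{enumerate}
\item[(a)] $\max(\lambda,\tau/2)\,|\nabla\sigma|^2\leq D$ and $\tau|\nabla P|^2\leq8(U+\tau)^2D$.
\item[(b)] $|\Div P-\sigma(\nabla U)|^2\leq8n(U+\tau)D$.
\item[(c)] $Q\geq-\tau\lambda^{-2}|\nabla\sigma||\nabla P|-\tau^2\lambda^{-4}|\nabla P|^2$ wherever $\lambda>0$.
\item[(d)] If $P$ is bounded, then $J\Div G+G\nabla J=\tau\sum_i\nabla_{V_i}\sigma_i$, where the vector fields $V_i$ are the columns of the adjugate of $P$.
\end{enumerate}
\end{lemma}

\begin{proof}
At a given point use the bases above, and write $P_{ijk}=(\nabla_kP)_{ij}$ and $\sigma_{ijk}=(\nabla_k\sigma)_{ij}$. By closedness and~\eqref{E:derivative},
\[
P_{ijk}=P_{ikj}\,,\qquad(\mu_i+\mu_j)\,\sigma_{ijk}=P_{ijk}-s_is_jP_{jik}\,.
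\]

(a) By~\eqref{E:basic}, the eigenvalue $(1\mp s_is_j)/(\mu_i+\mu_j)$ lies between $\tau/(8(U+\tau)^2)$ and $2/(\mu_i+\mu_j)$. The lower bound gives the second inequality. The upper bound gives
\begin{equation}\label{E:D}
\sum_{i,j,k}(\mu_i+\mu_j)\,\sigma_{ijk}^2\leq2D\,,
\end{equation}
which implies the first.

(b) The $i$-th component of $\Div P-\sigma(\nabla U)$ is
\[
\sum_j(P_{ijj}-s_is_jP_{jji})=\sum_j(\mu_i+\mu_j)\,\sigma_{ijj}\,.
\]
Apply the Cauchy--Schwarz inequality, \eqref{E:basic} and~\eqref{E:D}.

(c) Let $\omega_{ijk}=(P_{ijk}-P_{jik})/(\mu_i+\mu_j)$. Fix $i,j,k$ and put $x=P_{ijk}$, $y=P_{jki}$, $z=P_{kij}$. Then $\omega_{ijk}\omega_{ikj}=(x-y)(x-z)/((\mu_i+\mu_j)(\mu_i+\mu_k))$. The sum of this expression over the three cyclic permutations of $(i,j,k)$ is
\[
\frac{\mu_k(x-y)^2+\mu_i(y-z)^2+\mu_j(z-x)^2}{(\mu_i+\mu_j)(\mu_j+\mu_k)(\mu_k+\mu_i)}\ \geq\ 0\,.
\]
Thus $\sum\omega_{ijk}\omega_{ikj}\geq0$, and so
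\[
Q=\sum_{i,j,k}\sigma_{ijk}\sigma_{ikj}\geq-2|\nabla\sigma|\,|\nabla\sigma-\omega|-|\nabla\sigma-\omega|^2\,.
\]
Finally, $|\nabla\sigma-\omega|\leq\tau|\nabla P|/(2\lambda^2)$ because $1-s_is_j\leq\tau/\lambda$.

(d) The field $V_i$ is divergence free, since its Hodge dual is, up to sign, the product of the closed forms $P_j$ with $j\neq i$. Multiplying $PG=\tau\sigma$ by the adjugate gives $JG=\tau\sum_iV_i\otimes\sigma_i$. Now take the divergence.
\end{proof}

\subsection{The elliptic system}\label{SS:system}
Define two constants, independent of $\tau$, by
\[
L=1+\max_M\big(\trn{d\phi}+|\scal|+2n|\phi|^2\big)\,,\qquad K=L+\max_M|\Ric|\,.
\]
To a map $u\colon M\to\RR^n$ we associate the closed form $P=(d\phi+du)/K$, and with it all the quantities of Subsection~\ref{SS:polar}. The system we shall solve is
\begin{equation}\label{E:system}
\Div(P+\psi\sigma)=u\,,\qquad\psi=1-U\,.
\end{equation}
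Put $B=\sum_i\Ric(P_i,\sigma_i)+\langle\sigma,du\rangle$. Since $du=KP-d\phi$ and $\sum s_i\lambda_i\geq U$,
\begin{equation}\label{E:B}
B\geq LU-\trn{d\phi}\,.
\end{equation}
The next identity yields both the a priori estimate for~\eqref{E:system} and the curvature inequality.

\begin{lemma}\label{L:identity}
Let $\psi,\rho\in W^{1,2}\cap L^\infty$ be any functions, and suppose that $u\in W^{2,2}$ satisfies $\Div(P+\psi\sigma)=u$. Then
\[
\int_M\big\langle\Div(\psi\sigma),\Div(\rho\sigma)\big\rangle+\langle\nabla U,\nabla\rho\rangle+\rho\,(D+B)=0\,.
\]
\end{lemma}

\begin{proof}
Multiply the equation by $\Div(\rho\sigma)$ and integrate. The right-hand side becomes $-\int\rho\langle\sigma,du\rangle$. By~\eqref{E:bochner} and the symmetry of $\nabla P_i$,
\[
\int_M\big\langle\Div P,\Div(\rho\sigma)\big\rangle=\int_M\big\langle\nabla P,\nabla(\rho\sigma)\big\rangle+\rho\sum_i\Ric(P_i,\sigma_i)\,.
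\]
Moreover $\langle\nabla P,\nabla(\rho\sigma)\rangle=\rho D+\langle\nabla U,\nabla\rho\rangle$, because $\nabla_kU=\langle\sigma,\nabla_kP\rangle$.
\end{proof}

\begin{proposition}\label{P:existence}
For each $\tau\in(0,1]$, the system~\eqref{E:system} has a Lipschitz solution $u\in W^{2,2}$ such that $0<\psi\leq1$ almost everywhere and, with $a=\nabla\psi/\psi$,
\begin{equation}\label{E:bound}
\int_MG(a,a)+D+\frac1\psi\ \leq\ 2L\vol(M)\,.
\end{equation}
\end{proposition}

We use two standard regularity facts. First, for $c>0$ and $1<p<\infty$, the operator $c-\Delta$ is an isomorphism $W^{1,p}\to W^{-1,p}$ and $W^{2,p}\to L^p$. Second, let $A(x,\zeta)$ be uniformly Lipschitz and strongly monotone in $\zeta$, with $|\partial_xA|\leq C(1+|\zeta|)$. Then every $u\in W^{1,2}$ with $\Div A(x,du)\in L^2$ is locally of class $W^{2,2}$, by the method of difference quotients; see \cite[Chapter~II]{Gi83}.

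\begin{proof}
\emph{Step 1: an approximate system.}
For $h\in(0,1]$ we solve
\begin{equation}\label{E:approx}
\Div(P+\psi\sigma)=u\,,\qquad h(1-\Delta)\rho=U+\psi-1\,,\qquad\psi=\frac1{\max(\rho,1/2)}\,.
\end{equation}
Given $\rho\in L^2$, define $\psi\in(0,2]$ by the third equation. The first equation then has a unique solution $u\in W^{1,2}$, the minimizer of the coercive and strictly convex functional $\int\frac12|P|^2+\psi U+\frac1{2K}|u|^2$. Subtracting the equations for two weights $\psi,\tilde\psi$, testing with $u-\tilde u$ and using the convexity of $U$, we get
\[
\|P-\tilde P\|_{L^2}\leq\sqrt n\,\|\psi-\tilde\psi\|_{L^2}\,.
\]
Hence $\rho\mapsto h^{-1}(1-\Delta)^{-1}(U+\psi-1)$ is a continuous self-map of $L^2$ whose image is bounded in $W^{2,2}$. By Schauder's theorem it has a fixed point, which solves~\eqref{E:approx}.

We have $(K-\Delta)u=\Div(d\phi+K\psi\sigma)$, and $\psi\sigma$ is bounded. So $u\in W^{1,p}$ and then $\rho\in W^{2,p}$ for all finite $p$. In particular $\rho\in C^1$. On the set $\{\rho<1/2\}$ we have $-h\Delta\rho=U+1-h\rho>0$, and testing with $(1/2-\rho)_+$ shows that this set is empty. Thus $\psi=1/\rho\in C^1$, and the second regularity fact gives $u\in W^{2,2}$.

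\emph{Step 2: the estimate.}
Apply Lemma~\ref{L:identity} to these $\psi$ and $\rho$. Put $a=\nabla\psi/\psi$ and $r=U+\psi-1\in W^{1,2}$. Then
\[
\big\langle\Div(\psi\sigma),\Div(\rho\sigma)\big\rangle=|H|^2-|\sigma(a)|^2\,,\qquad
\langle\nabla U,\nabla\rho\rangle=|a|^2+\langle\nabla r,\nabla\rho\rangle\,.
\]
By~\eqref{E:B} we have $B\geq1+L(U-1)$, that is, $\rho B\geq\rho-L+Lr\rho$. From $r=h(1-\Delta)\rho$ we get $\int r\rho\geq0$ and $\int\langle\nabla r,\nabla\rho\rangle+r\rho=h^{-1}\int r^2$. Since $L\geq1$ and $|a|^2-|\sigma(a)|^2=G(a,a)$, we conclude that
\begin{equation}\label{E:approxbound}
\int_MG(a,a)+\rho D+\rho+\frac{r^2}h\ \leq\ L\vol(M)\,.
\end{equation}
As $\rho\geq1/2$, the approximate solutions satisfy~\eqref{E:bound}.

\emph{Step 3: the limit $h\to0$, with $\tau$ fixed.}
By~\eqref{E:approxbound} and Lemma~\ref{L:pointwise}(a), $r\to0$ in $L^2$ and $\sigma$ is bounded in $W^{1,2}$. Along a subsequence, $r\to0$ almost everywhere, and $\sigma$ converges almost everywhere and weakly in $W^{1,2}$. Since $U\leq1+r$, we have
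\[
\lambda_i\leq3+2|r|\,,\qquad G\geq\frac{\tau}{4+2|r|}\,.
\]
Therefore $P=\tau\sigma G^{-1}$ converges almost everywhere and in $L^2$. The first equation in~\eqref{E:approx} gives $\int u=0$, so $u$ converges in $W^{1,2}$. The bounded functions $\psi=1-U+r$ converge almost everywhere, and the limit solves~\eqref{E:system}. In the limit $\lambda_i\leq3$ and $G\geq\tau/4$. Hence $u$ is Lipschitz and $P=\tau\sigma G^{-1}\in W^{1,2}$.

It remains to pass to the limit in~\eqref{E:bound}. Fatou's lemma handles $1/\psi$ and shows that the limit of $\psi$ is positive almost everywhere. The functions $\log\psi$ are bounded in $L^2$ by~\eqref{E:bound}. Their gradients $a$ are bounded in $L^{4/3}$, by H\"older's inequality and $\tau|a|^2\leq(4+2|r|)\,G(a,a)$. So $a$ converges weakly to the corresponding field of the limit. Finally, $G(a,a)$ and $D$ are positive definite quadratic forms in $a$ and $\nabla\sigma$ whose coefficients are continuous functions of $P$. By Egorov's theorem these coefficients converge uniformly outside sets of arbitrarily small measure, so both integrals are lower semicontinuous.
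\end{proof}

\subsection{Proof of Theorem~\ref{T:inequality}}\label{SS:proof}
Suppose that the minimum is positive. Then there are $c,\epsilon_0>0$ such that the function $q=(|\phi|-\epsilon_0)_+$ satisfies
\begin{equation}\label{E:contrary}
\scal+q^2-2\trn{d\phi}\geq2c\qquad\text{on }M\,.
\end{equation}
Let $u$ be given by Proposition~\ref{P:existence}. Since $U\leq1$, we have $\lambda_i\leq3$ and $|J|\leq3^n$.

\emph{The test function.}
Fix a smooth function $\beta_0\colon\RR^n/\Lambda\to[0,1]$, not identically zero and supported in $\{|y|\leq\epsilon_0\}$, and put $\beta=\beta_0\circ(\phi+u)$. The Lipschitz map $\phi+u$ is homotopic to $\phi$ and has differential $KP$. Therefore
\[
\int_M\beta J=K^{-n}\deg(\phi)\int_{\RR^n/\Lambda}\beta_0>0\,.
\]
Let $\xi=J\sqrt\psi$. The Cauchy--Schwarz inequality gives $(\int\beta J)^2\leq3^n\int\psi^{-1/2}\cdot\int\beta\xi_+$. By~\eqref{E:bound}, it follows that $\int\beta\xi_+\geq m$ for some $m>0$ independent of $\tau$. For $\delta>0$ define
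\begin{equation}\label{E:eta}
\eta=\beta\,(\xi-\delta)_+\,,\qquad\text{so that}\qquad\int_M\eta\geq m-\delta\vol(M)\,.
\end{equation}
On $\Omega=\{\eta>0\}$ we have $J>\delta$, $\lambda_i>3^{1-n}\delta$ and $\psi>9^{-n}\delta^2$. Replacing $\psi$ by $\max(\psi,9^{-n}\delta^2)$ changes neither $\eta$ nor $\eta/\psi$, so both lie in $W^{1,2}\cap L^\infty$. Their gradients vanish almost everywhere outside $\Omega$.

\emph{The integral identity.}
Take $\rho=\eta/\psi$ in Lemma~\ref{L:identity}. As $\nabla U=-\psi a$, the first two terms of the integrand add up to
\[
\big\langle H+\sigma(a),\,\Div(\eta\sigma)-\eta\sigma(a)\big\rangle-\langle a,\nabla\eta-\eta a\rangle
=\big\langle H,\Div(\eta\sigma)\big\rangle+G(\eta a-\nabla\eta,a)\,.
\]
Next apply~\eqref{E:bochner} to $V=\sigma_i$ and $W=\eta\sigma_i$, and sum over $i$. From $\sum\sigma_i\otimes\sigma_i=g-G$ we obtain $\sum\Ric(\sigma_i,\sigma_i)=\scal-\langle\Ric,G\rangle$ and $\sum\nabla_{\sigma_i}\sigma_i=-\Div G-\sum H_i\sigma_i$. Hence
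\[
2\int_M\big\langle H,\Div(\eta\sigma)\big\rangle
=\int_M\eta\big(\scal+|H|^2+Q-\langle\Ric,G\rangle\big)-\langle\nabla\eta,\Div G\rangle\,.
\]
Lemma~\ref{L:identity} thus becomes
\begin{equation}\label{E:sum}
\int_\Omega I_1+I_2+I_3=0\,,
\end{equation}
where
\begin{align*}
I_1&=\frac\eta\psi\,\big(\psi\scal+\psi|H|^2+2D+2B\big)\,,\\
I_2&=\eta\,\big(Q-\langle\Ric,G\rangle\big)\,,\\
I_3&=2\,G(\eta a-\nabla\eta,a)-\langle\nabla\eta,\Div G\rangle\,.
\end{align*}
We bound these three terms from below on $\Omega$.

\emph{The main term.}
On $\Omega$ we have $|\phi+u|\leq\epsilon_0$, and so $|u|\geq q$. The system~\eqref{E:system} says that $u=\psi H+\Div P-\sigma(\nabla U)$. By Lemma~\ref{L:pointwise}(b) and $\psi\leq1$,
\[
2q^2\leq2q|u|\leq\big(q^2+\psi|H|^2\big)+\big(4n(U+\tau)q^2+2D\big)\,.
\]
Together with $\psi=1-U$ and~\eqref{E:B}, this shows that the bracket in $I_1$ is at least
\[
\big(\scal+q^2-2\trn{d\phi}\big)+U\big(2L-\scal-4nq^2\big)-4n\tau q^2\,.
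\]
The middle term is nonnegative by the choice of $L$. So~\eqref{E:contrary} and $\psi\leq1$ give $I_1\geq c\,\eta$ for all small $\tau$.

\emph{The remaining terms.}
Below, the constants in $O(\cdot)$ may depend on $\delta$ but not on $\tau$. Put $b=\nabla J/J$ on $\Omega$. By~\eqref{E:basic} and Lemma~\ref{L:pointwise}(a), on $\Omega$ we have
\[
G=O(\tau)\,,\qquad|\nabla\sigma|=O\big(\sqrt D\,\big)\,,\qquad|a|+|b|+|\nabla P|=O\big(\sqrt{D/\tau}\,\big)\,.
\]
Lemma~\ref{L:pointwise}(c) now gives $I_2\geq-O(\sqrt\tau\,(1+D))$. Moreover, by Lemma~\ref{L:pointwise}(d) and $\nabla\beta=O(1)$,
\[
\Div G=-Gb+O\big(\tau\sqrt D\,\big)\,,\qquad\nabla\eta=\beta\xi\,\big(b+\tfrac12a\big)+O(1)\,.
\]
Up to an error $O(\sqrt\tau\,(1+D))$, the term $I_3$ therefore equals
\begin{multline*}
2\beta(\xi-\delta)\,G(a,a)+\beta\xi\,G\big(b+\tfrac12a,\,b-2a\big)\\
=\beta\xi\,\big(G(a,a)-\tfrac32G(a,b)+G(b,b)\big)-2\beta\delta\,G(a,a)\ \geq\ -2\delta\,G(a,a)\,.
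\end{multline*}

\emph{Conclusion.}
Insert the three bounds into~\eqref{E:sum} and use~\eqref{E:bound} and~\eqref{E:eta}. For all small $\tau$ we obtain
\[
0\ \geq\ cm-(c+4L)\vol(M)\,\delta-C_\delta\sqrt\tau\,,
\]
where $c$, $m$ and $L$ depend on neither $\delta$ nor $\tau$, and $C_\delta$ does not depend on $\tau$. Letting first $\tau\to0$ and then $\delta\to0$ gives $cm\leq0$, a contradiction.
\hfill$\square$

\section{\bf A doubling construction}\label{S:doubling}

Theorem~\ref{T:inequality} concerns closed manifolds and maps to tori, while enlargeability provides maps from possibly open manifolds to spheres. As in~\cite{CS21}, we connect the two by doubling a band. The resulting estimate has the same constant as the one obtained there from minimal slicings.

\begin{corollary}\label{C:band}
Let $(X,g)$ be an oriented Riemannian $n$-manifold without boundary, with $\scal(g)\geq k_0>0$. Let $(f',t)\colon X\to T^{n-1}\times(-l,l)$ be a smooth proper map of nonzero degree with $|dt|\leq\epsilon$. Then $l\sqrt{k_0}\leq\pi\epsilon$.
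\end{corollary}

\begin{proof}
After rescaling $g$ and $t$ we may assume that $k_0=\epsilon=1$. Suppose that $l>\pi$, and choose $l_0\in(\pi,l)$ and $\kappa\in\big(\frac{\pi}{2l_0},\frac12\big)$. The set $Y_0=\{|t|\leq l_0\}$ is compact, so it lies in the interior of a compact domain $Y\subset X$ with smooth boundary. Let $M$ be the double of $Y$. Regard $Y_0$ as a subset of the first copy of $Y$, and give $M$ a metric which agrees with $g$ near $Y_0$.

Composing $f'$ with the folding map $M\to Y$ and smoothing away from $Y_0$, we extend $f'|_{Y_0}$ to a smooth map $f'\colon M\to T^{n-1}$. Choose a flat metric on $T^{n-1}$ so small that $2\trn{df'}<1-2\kappa$ on $M$.

Let $R>0$. Since $\kappa l_0>\pi/2$, there is a smooth function $\gamma$ on $[-l_0,l_0]$ with $0\leq\gamma'\leq\kappa$ which equals $\pm\arctan R$ near $\pm l_0$. Define a smooth map $\theta\colon M\to\RR/2R\ZZ$ by $\theta=\tan\gamma(t)$ on $Y_0$ and $\theta=R$ elsewhere, and let
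\[
\phi=(f',\theta)\colon M\longrightarrow T^{n-1}\times\RR/2R\ZZ\,.
\]
A point whose last coordinate differs from $R$ has all its preimages in $Y_0$. Counting them for a regular value shows that $\deg\phi=\deg(f',t)\neq0$.

On $Y_0$ we have $|\phi|\geq|\theta|$ and $|d\theta|\leq\kappa(1+\theta^2)$, so that
\[
\scal+|\phi|^2-2\trn{d\phi}\ \geq\ (1-2\kappa)(1+\theta^2)-2\trn{df'}\ >\ 0\,.
\]
Outside $Y_0$ we have $|\phi|\geq R$ and $d\theta=0$, so the left-hand side is at least $\min_M\scal+R^2-1$. The metric on $M$ does not depend on $R$. For large $R$ this contradicts Theorem~\ref{T:inequality}.
\end{proof}

\subsection{Proof of Theorem~\ref{T:main}}
Let $g$ be a metric with $\scal(g)\geq k_0>0$ on a connected oriented $n$-manifold; in particular $n\geq2$. Fix a point $p\in S^n$ and an embedding of $T^{n-1}\times[-1,1]$ into $S^n\setminus\{p\}\cong\RR^n$, namely a tubular neighborhood of an embedded hypersurface $T^{n-1}$. Let $c_n$ be a bound, in the round metric, for the differential of the projection of this band to $[-1,1]$.

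Consider a Riemannian covering and an $\epsilon$-contracting map $f$ from it to $S^n$ which has nonzero degree and is constant outside a compact set. After a rotation, that constant value is $p$. Let $X=f^{-1}\big(T^{n-1}\times(-1,1)\big)$. The restriction $f=(f',t)\colon X\to T^{n-1}\times(-1,1)$ is proper, has nonzero degree, and satisfies $|dt|\leq c_n\epsilon$. By Corollary~\ref{C:band},
\[
\epsilon\ \geq\ \frac{\sqrt{k_0}}{\pi c_n}\,.
\]
This bound depends neither on the covering nor on $f$, so $g$ is not enlargeable. The second assertion follows because positive scalar curvature on a closed manifold is uniformly positive.
\hfill$\square$

\end{document}
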